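\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\bs}{\mathbin{\natural}}

\title{Flexible Weinstein manifolds admit Reeb flows of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the boundary of a flexible Weinstein domain of dimension at least eight, or of a subcritical Weinstein domain of any dimension, carries a Reeb flow all of whose recurrent orbits are quasi-periodic. Such a flow has zero topological entropy. It follows that, from dimension seven on, the topology of a Weinstein fillable contact manifold never forces chaotic Reeb dynamics.
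\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some problems and questions}
A closed contact manifold \emph{forces entropy} if each of its Reeb flows has positive topological entropy. Above dimension three, the known examples are detected by the exponential growth of a Floer theoretic invariant. They include the cosphere bundles studied by Macarini--Schlenk \cite{MS} and the exotic spheres of Alves--Meiwes \cite{AM}. C\^ot\'e \cite{Cote} produced many more by following the multiplicative growth of wrapped Floer cohomology through handle attachments, products and plumbings. He also observed that this growth can disappear when a single attaching sphere is made loose.

Once the Floer theory is gone, these methods say nothing about the dynamics. One is left with the following questions.
\begin{enumerate}
\item\label{q:flex} Can the boundary of a subcritical or flexible Weinstein domain force entropy?
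\item\label{q:top} Can entropy be forced by the underlying almost contact manifold of a Weinstein boundary, for instance that of the cosphere bundle of a hyperbolic manifold?
\item\label{q:group} Can entropy be forced by the fundamental group, as it is for geodesic flows \cite{Din}?
\item\label{q:affine} Exponential growth both forces entropy and prevents a Weinstein manifold from being an affine variety \cite{McL,Cote}. Does the second property imply the first?
\end{enumerate}

\subsection{What is known?}
In dimension three, the answer to \eqref{q:flex}--\eqref{q:group} is yes. Cristofaro-Gardiner and Edtmair \cite{CGE} recently proved that every Reeb flow on a non-graph manifold has positive entropy; the nondegenerate case is due to Colin--Dehornoy--Rechtman \cite{CDR}. This applies to Legendrian surgery on a sufficiently stabilized hyperbolic knot, which is the low-dimensional analog of a flexible handle attachment. Conversely, Geiges--Hedicke--Sa\u{g}lam constructed Reeb flows of zero entropy on all graph manifolds and for all contact structures on $S^3$ \cite{GHS}, and they determined which overtwisted $3$-manifolds force entropy \cite{GHS2}.

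In higher dimensions, the zero entropy examples that we know of come from torus actions, integrable systems or normal crossing compactifications. The entropy normalized by volume can be made arbitrarily small on every contact manifold \cite{AASS}, including those which force entropy. On flexible boundaries, Lazarev \cite{Laz} controls the indices of closed orbits below any given action. This does not bound their number: surgery typically creates a closed orbit for every short cyclic word of Reeb chords \cite{BEE,Laz}. As far as we know, \eqref{q:flex} was open even for subcritical domains.

\subsection{The contribution of this paper}
We call a flow \emph{tame} if all of its recurrent orbits are quasi-periodic (Definition \ref{def:tame}).

\begin{theorem}\label{thm:main}
Let $X$ be a flexible Weinstein domain of dimension at least $8$, or a subcritical Weinstein domain of any dimension. Then the contact structure on $\p X$ is defined by a smooth contact form whose Reeb flow is tame. In particular, this flow has zero topological entropy.
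\end{theorem}

There is no assumption on the fundamental group, the intersection form or the Chern classes. The theorem gives a negative answer to \eqref{q:flex} and \eqref{q:top} for contact manifolds of dimension at least $7$, and to \eqref{q:group} and \eqref{q:affine} for those of dimension at least $5$; see Section \ref{sec:app}. We are not able to treat flexible $6$-dimensional domains with critical handles.

Here is the idea. One tries to attach all critical handles inside a region $W\times S^1$ on which the Reeb flow is periodic. This preserves tameness if the attaching regions have disjoint projections to $W$. In general they cannot, because the projected spheres have nonzero intersection numbers. However, it suffices for the projections to be subdomains cut out by \emph{Poisson commuting} functions with tame flows (Proposition \ref{prop:sum}). Our main construction shows that flexible subdomains of this kind realize arbitrary intersection numbers in $\Z[\pi_1W]$ (Proposition \ref{prop:model}).

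\subsection{Context and attributions}
Our gluing operation is Avdek's Liouville connect sum \cite{Avd}. Proposition \ref{prop:sum} can be viewed as a generalization of the connected sum of integrable $3$-dimensional flows in \cite{GHS}. We depend throughout on the $h$-principles of \cite{CE,EM}, and in the lowest dimension on \cite{BEM,CMP}. The normal form of Lemma \ref{lem:normal} is modeled on Harer's construction of achiral Lefschetz fibrations \cite{Har}, and our treatment of intersection numbers follows Wall \cite[Ch.~5]{Wall}.

\section{Main definitions}

\subsection{Tame flows}
A point $x$ is \emph{recurrent} for a smooth flow $\phi^t$ on $M$ if $\phi^{t_i}(x)\to x$ for some sequence with $|t_i|\to\infty$. It is \emph{quasi-periodic} if there is a smooth map $u:T^k\to M$, with $k\geq0$ and $u(0)=x$, which intertwines a linear flow with $\phi^t$. After passing to a subtorus, we always assume that the linear flow has dense orbits. The image of $u$ is then the orbit closure of $x$.

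\begin{definition}\label{def:tame}
A flow is \emph{tame} if every recurrent point is quasi-periodic. A contact form is tame if its Reeb flow is. A Liouville domain is tame if the contact structure on its boundary has a tame contact form.
\end{definition}

Products and constant multiples of tame flows are tame. An autonomous Hamiltonian flow on a surface is tame, since its recurrent points are fixed or periodic.

\begin{lemma}\label{lem:tame}
Let $M$ be a closed manifold.
\begin{enumerate}[(i)]
\item A tame flow on $M$ has zero topological entropy.
\item Let $\alpha$ be a contact form on $M$ with Reeb field $R$. If $fR$ is tame for some positive function $f$, then $\alpha$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An ergodic measure has a point which is both recurrent and generic. It is therefore the image of Haar measure under some $u$ as above, and has zero entropy. Apply the variational principle.

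(ii) The two flows have the same recurrent points. Let $u:T^k\to M$ relate a constant vector field $V$ with dense orbits to $fR$. The form $u^*d\alpha$ is $V$-invariant, so it has constant coefficients. Being exact, it vanishes. Hence $u^*\alpha=a+dg$, where $a$ has constant coefficients and $g(0)=0$. We have $a(V)+dg(V)=f\circ u>0$, and averaging gives $a(V)>0$. The map $\theta\mapsto\theta+g(\theta)V/a(V)$ is thus a local diffeomorphism homotopic to the identity, hence a diffeomorphism. It sends $V/(f\circ u)$ to the constant field $V/a(V)$.
\end{proof}

If a contact form in dimension $2k-1$ is invariant under an effective action of $T^k$, its Reeb flow is linear on each orbit of the torus. We call such a form \emph{toric}. For tameness, one symmetry fewer suffices.

\begin{lemma}\label{lem:torus}
A contact form $\alpha$ on a closed connected $(2k+1)$-manifold which is invariant under an effective action of $T=T^k$ is tame.
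\end{lemma}

\begin{proof}
Let $x$ be recurrent. If $R(x)$ is tangent to $T\cdot x$, the flow is linear on this orbit. Suppose it is not. Let $K$ be the identity component of the stabilizer of $x$, and let $d=\dim K$. As $K$ acts faithfully on $\ker\alpha_x$, the component $M'$ of its fixed locus through $x$ is an invariant contact submanifold of dimension at most $2k+1-2d$.

For a generator $v$ of the action, the function $\alpha(v)$ is invariant under $\R\times T$ and has differential $-\iota_vd\alpha$. By our assumption on $R(x)$, we obtain $k-d$ such functions on $M'$ which are independent at $x$. Near $x$, their common level set is a manifold of dimension at most $k+1-d$. It therefore agrees with the local orbit of $\R\times T$, which has this dimension. Recurrence now gives $\phi^\tau(x)=\exp(\tau v)x$ for some $\tau\neq0$ and some $v$. The map $(s,g)\mapsto g\exp(-sv)\phi^s(x)$, defined on $\R/\tau\Z\times T$, shows that $x$ is quasi-periodic.
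\end{proof}

\subsection{Liouville domains and Zoll charts}
We write $\lambda$ for the Liouville form, $Z$ for the Liouville field and $\rho$ for the radial coordinate, so that $\lambda=\rho\,\lambda|_{\p X}$ off the skeleton. Corners are tacitly rounded. A Liouville domain is called Weinstein, subcritical or flexible if it is Liouville homotopic to such a domain; the contact boundary depends only on the homotopy class. If $X$ is tame, we move $\p X$ inside the completion so that $\lambda|_{\p X}$ is tame.

\begin{definition}
A \emph{Zoll chart} in $(M,\alpha)$, with \emph{base} a compact exact symplectic manifold $(B,\lambda)$, is a codimension zero embedding $B\times\R/T\Z\to M$ which pulls $\alpha$ back to $\lambda+dt$.
\end{definition}

The period $T$ plays no role, and we write $B\times S^1$. If $G\to B$ is an exact symplectic embedding of codimension zero, then shifting $t$ by a function on $G$ gives a Zoll chart with base $G$.

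Suppose that a Liouville domain $G$ has two disjoint embeddings as a hypersurface in $\p X$, both pulling $\lambda_X$ back to $\lambda_G$. Here $X$ and $G$ may be disconnected. The \emph{sum along $G$} is obtained by attaching the product of $G$ with a $2$-dimensional Weinstein $1$-handle. If $X$ and $G$ are Weinstein, this attaches one Weinstein $(k+1)$-handle for each $k$-handle of $G$; see \cite{Avd} and \cite[Sec.~3.1]{Eli}.

\subsection{Miscellaneous facts}
A \emph{formal embedding} of almost complex manifolds is a smooth codimension zero embedding, together with a homotopy from the pulled back almost complex structure to the given one.

\begin{fact}[{\cite[Chs.~13--14]{CE}}]\label{f:CE}
In dimension $2n\geq6$, an almost complex handlebody with handles of index at most $n$ has a flexible Weinstein structure with the same handles, in the given almost complex class. Flexible structures in the same class are Weinstein homotopic.
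\end{fact}

\begin{fact}[{\cite[Sec.~6]{EM}, as stated in \cite[Thm.~2.3(1)]{EOY}}]\label{f:EM}
Let $G$ be a flexible domain of dimension at least $6$, or a subcritical domain. Any formal embedding of $G$ into the completion of a Liouville domain is formally isotopic to an exact symplectic embedding.
\end{fact}

The subcritical case is Gromov's $h$-principle. After multiplying $\lambda_G$ by a small constant, the Liouville flow moves the image into the domain itself. Such rescalings do not affect tameness, and we make them without comment.

\begin{fact}[{\cite[Sec.~4]{Eli}; see also \cite[Prop.~2.19]{BC}}]\label{f:loose}
The sum of flexible domains $X_1,X_2$ along a Weinstein hypersurface $G$ is flexible if $G$ is loose in $\p X_2$, meaning that each Legendrian cell of its skeleton has a loose chart missing the other cells. A flexible hypersurface of dimension at least $6$ is loose, and so is the cotangent thickening of a loose Legendrian.
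\end{fact}

We will also use that if $\gamma$ is a stabilized Legendrian knot in $(M^3,\alpha)$ and $\dim Q\geq1$, then $\gamma\times Q$ is loose in $(M\times T^*Q,\alpha+\lambda_{\mathrm{can}})$. Indeed, a loose chart is the product of a zigzag with a large cotangent box, and $T^*Q$ contains such boxes of every size.

As an almost complex manifold, a sum along subdomains of Zoll bases makes sense for formal embeddings, and depends only on their formal isotopy classes. Call a formal embedding $S^k\times D^{2n-k}\to B^{2n}$ \emph{standard} if the underlying smooth map is the standard one.

\begin{lemma}\label{lem:handle}
Let $(W^{2n},J)$ be almost complex, and let $\nu=S^k\times D^{2n-k}\subset W$ with $k\leq 2n-2$. Attach a $(k+1)$-handle to $W\times D^2$ along $\nu\times I$, where $I\subset\p D^2$ is an arc. Up to homotopy, every extension of $J\oplus i$ over the handle is given by the sum with $B^{2n}\times D^2$ along $\nu$, for some standard formal embedding $\nu\to B^{2n}$.
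\end{lemma}

\begin{proof}
Identify $D^{k+1}\times D^{2n-k}$ with $B^{2n}\times[0,1]$ so that $\nu$ is standard in $B^{2n}\times\{0\}$. The handle becomes $B^{2n}\times D^2$, and its almost complex structure is homotopic to the standard one. Restrict this homotopy to $\nu$. The inclusion
\begin{equation}\label{eq:stable}
SO(2n)/U(n)\to SO(2n+2)/U(n+1)
\end{equation}
is the fiber of a bundle over $S^{2n}$, so it is $(2n-1)$-connected. Since $k+1\leq2n-1$, the restricted homotopy can be deformed, relative to its ends, to one of the form $J_s\oplus i$.
\end{proof}

\section{Operations which preserve tameness}

\subsection{Products}

\begin{proposition}\label{prop:product}
If $X_1,X_2$ are tame, then $\p(X_1\times X_2)$ has a tame contact form equal to $\lambda_1+\lambda_2$ on $\p X_1\times X_2$. A Zoll chart in $\p X_1$ with base $B$ thus gives one with base $B\times X_2$. In particular, $X_2\times\p D^2$ is a Zoll chart for a tame form on $\p(X_2\times D^2)$.
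\end{proposition}

\begin{proof}
Choose proper functions $f_i(\rho_i)\geq0$ on the completions, with $f_i'>0$ wherever $f_i>0$. We require that $f_1$ vanish for $\rho_1\leq1/2$, that $f_1(1)=1$, and that $f_2$ vanish on $X_2$. The hypersurface $\{f_1+f_2=1\}$ is transverse to $Z$. On it, the Hamiltonian flow of $f_1+f_2$ is the restriction of a product of tame flows. Apply Lemma \ref{lem:tame}(ii).
\end{proof}

\subsection{Sums along commuting subdomains}
Let $G\subseteq F$ be a Liouville subdomain. A \emph{cutoff} for $G$ is a smooth function $\chi:F\to[0,2]$ which is supported in the interior of $G$, equals $2$ near the skeleton of $G$, and satisfies $Z\chi\leq0$, with strict inequality on $\chi^{-1}(1)$.

\begin{definition}
Liouville subdomains $G_1,\dots,G_m\subseteq F$ \emph{commute tamely} if they have Poisson commuting cutoffs $\chi_j$ such that every linear combination $\sum v_j\chi_j$ has tame Hamiltonian flow.
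\end{definition}

The basic example is $m=1$ with $G_1=F$ tame, the cutoff being a function of $\rho$.

\begin{proposition}\label{prop:sum}
Let $G_1,\dots,G_m\subseteq F$ commute tamely. Suppose that $\lambda|_{\p X}$ is tame and has pairwise disjoint Zoll charts with bases $F,G_1,\dots,G_m$. Choose distinct $\theta_j\in S^1$, and form the sum joining $G_j\times\{\theta_j\}\subset F\times S^1$ to $G_j\times\{0\}\subset G_j\times S^1$ for all $j$. Its boundary has a tame contact form which agrees with $\lambda|_{\p X}$ outside these charts.
\end{proposition}

\begin{proof}
Take discs $D_0,\dots,D_m$ with Liouville forms $r\,dt$, where $r\leq1$ and $t$ has the period of the corresponding chart. Join $\theta_j\in\p D_0$ to $0\in\p D_j$ by a Weinstein $1$-handle for each $j\geq 1$, and let $\Sigma$ be the completion. Extend $r$ to an exhausting Lyapunov function whose only critical points in $\{r\geq1\}$ are the saddles $z_j$ of the handles, with $r(z_j)=2$.

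Define $Z$-invariant functions $\psi_j:\{r>0\}\to[0,1]$ as follows. On $\p D_0$ they are bump functions with disjoint supports, and $\psi_j=1$ near $\theta_j$. On $\p D_i$ with $i\geq1$ we set $\psi_j=\delta_{ij}$. Since $\psi_j=\delta_{ij}$ near both feet of the $i$th handle, it extends smoothly by this constant across the unstable manifold of $z_i$. On $F\times\{r>0\}$, put
\[
\Phi(x,z)=r(z)-\sum_j\chi_j(x)\psi_j(z).
\]
The Zoll charts are strictly contactomorphic to $F\times\p D_0$ and $G_j\times\p D_j$. The Liouville flow extends this identification to collars, and we use it to attach the region $\{r\geq1,\ \Phi\leq1\}$ to $X$. Near the edges of the charts, and over $(F\setminus G_j)\times\p D_j$, this region has no thickness and nothing is attached. Call the result $X'$.

The new part of $\p X'$ lies in $\{\Phi=1\}$. In the expression $Z\Phi=Zr-\sum\psi_jZ\chi_j$, both terms are nonnegative. The first vanishes only if $z=z_j$ for some $j$. In that case $\Phi=1$ gives $\chi_j(x)=1$, and the second term is positive. So $X'$ is a Liouville domain. It contains the product of a neighborhood of the skeleton of $G_j$ with a thin copy of the $j$th handle, and the backward Liouville flow takes $X'$ into the union of these pieces with $X$. Hence $X'$ is the required sum.

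By Lemma \ref{lem:tame}(ii), it remains to show that a recurrent point $(x,z)$ of the Hamiltonian flow of $\Phi$ is quasi-periodic. The numbers $c_j=\chi_j(x)$ are conserved, because the $\chi_j$ commute. Thus $z(t)$ follows the autonomous Hamiltonian $r-\sum c_j\psi_j$ on a surface. Being recurrent, it has some period $\tau>0$ (it may be constant). Let $\Psi$ be the action of $\R^m$ on $F$ generated by the functions $-\chi_j$. Then
\[
x(t)=\Psi^{a(t)}(x),\qquad a_j(t)=\int_0^t\psi_j(z(s))\,ds.
\]
Write $a(t)=tv+p(t)$, where $p$ is $\tau$-periodic and $p(0)=0$. Along a sequence of return times we have $p(t_i)\to0$, so $x$ is recurrent for $\Psi^{tv}$. By hypothesis it is quasi-periodic for this flow, say via $u:T^k\to F$. The $\chi_j$ are constant on the image of $u$. Therefore
\[
T^k\times\R/\tau\Z\to F\times\Sigma,\qquad(\theta,s)\mapsto\big(\Psi^{p(s)}u(\theta),z(s)\big)
\]
intertwines a linear flow with the flow of $\Phi$.
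\end{proof}

The proof only uses a collar of the charts. Taking $F=G_1$ to be a ball, it therefore also produces tame forms on contact connected sums of manifolds which need not be closed or fillable.

\subsection{Subcritical handle attachments in low dimensions}

\begin{lemma}\label{lem:sub}
A subcritical domain $V$ of dimension at most $6$ has a tame boundary form which admits a Zoll chart.
\end{lemma}

\begin{proof}
Liouville surfaces are tame. If $V$ has only $0$- and $1$-handles, it is the product of a surface with a ball, and Proposition \ref{prop:product} applies. Otherwise $\dim V=6$, and $V$ is obtained from $U\times D^2$ by attaching $2$-handles, where $U^4$ has only $0$- and $1$-handles. After a smooth isotopy, the attaching regions are $\nu_j\times I$ for disjoint copies $\nu_j\subset U$ of $S^1\times D^3$.

Give $\nu_j$ the tame subcritical structure $D^*S^1\times D^2$. Its almost complex structure is unique up to homotopy, so $\nu_j\subset U$ can be made a formal embedding. Lemma \ref{lem:handle} provides formal embeddings $\nu_j\to B^4$. Make all of these exact by Fact \ref{f:EM}, and form the sums with copies of $B^4\times D^2$. The result is tame by Propositions \ref{prop:product} and \ref{prop:sum}, and part of the chart $U\times S^1$ survives. It is subcritical and in the almost complex class of $V$, so Fact \ref{f:CE} finishes the proof.
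\end{proof}

\subsection{Changing the binding}
To make $W\times\p D^2$ a Zoll chart, Proposition \ref{prop:product} needs $W$ to be tame. We will know this by induction when $\dim W\geq8$. In dimension $6$ we instead make the binding $\p W$ overtwisted, after which only its formal class matters.

\begin{proposition}\label{prop:binding}
Let $W^6$ be a connected Weinstein domain such that $\p W$ smoothly bounds a handlebody $V$ with handles of index at most $2$. Then, up to Liouville homotopy, $W\times D^2$ has a tame boundary form for which $W\times\p D^2$ is a Zoll chart.
\end{proposition}

\begin{proof}
\emph{Step 1: an overtwisted submanifold of $S^7$.}
Choose an embedded path $x(s)$, $s\in[0,1)$, in the simplex $\{x_i\geq0,\ x_1+x_2+x_3=1\}$, with each $\sqrt{x_i}$ smooth. We ask that it equal $(1-s^2,s^2,0)$ for small $s$ and then pass to the interior. We also ask that the vector $(x_1-x_3,x_2-x_3)$ be nonzero and turn through an angle $3\pi/2$, with positive angular speed for $s>0$. On the open solid torus
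\[
P=\big\{(\sqrt{x_1}\,e^{ia},\sqrt{x_2}\,e^{ib},\sqrt{x_3}\,e^{-ia-ib})\big\}\subset S^5,
\]
the standard contact form restricts to $(x_1-x_3)\,da+(x_2-x_3)\,db$. So $P$ is an overtwisted contact submanifold, and near its core the Reeb flow is the Hopf flow.

The standard $S^7$ contains $(S^5\times\C,\alpha_{\mathrm{std}}+\lambda_{\mathrm{std}})$ as an open subset. Let $N=P\times\C$, with induced form $\alpha_N$. It is overtwisted by \cite[Thm.~3.2]{CMP}, and it contains a Zoll chart. It is preserved by a $3$-torus acting linearly on $S^7$, and $\alpha_N$ is toric.

\emph{Step 2: a tame form on $N\#\p W$.}
The almost complex structure along $\p W=\p V$ extends over $V$. Indeed, $SO(6)/U(3)=\C P^3$, so the only obstruction lies in $H^3(V,\p V;\Z)\cong H_3(V;\Z)=0$. Thus $V$ has a subcritical Weinstein structure for which $\p V$ and $\p W$ are homotopic as almost contact manifolds. By \cite[Thm.~1.2]{BEM}, there is a contactomorphism $N\#\p W\cong N\#\p V$ which is the identity outside a compact set. Lemma \ref{lem:sub} and the remark after Proposition \ref{prop:sum} now give a tame contact form $\alpha'$ on $N\#\p W$. It equals $\alpha_N$ on $N\setminus N_1$, for some compact $T^3$-invariant set $N_1$ containing the ball used in the connected sum.

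Fix an invariant, compactly supported function $h:N\to[0,1]$ equal to $1$ near $N_1$. Since $N$ retracts equivariantly to an orbit, its normal bundle in $S^7$ is $N\times\C$ with $T^3$ acting through a character. By the equivariant neighborhood theorem, the standard $S^7$ has a $T^3$-invariant contact form which equals $\alpha_N+|w|^2d\arg w$ on $N_2\times\{|w|^2\leq\epsilon\}$, where $N_2$ is an invariant neighborhood of $\operatorname{supp}h$. This form is tame by Lemma \ref{lem:torus}.

\emph{Step 3: inserting $W$.}
Join $W$ to the positive end of $(N\times[1,3],r\alpha_N)$ by a $1$-handle, and let $C$ be the positive completion. Its positive end is modeled on $N\#\p W$. For $L$ large, extend $r$ from $N\times[1,2]$ to $C$ so that
\begin{itemize}
\item $r$ is the radial coordinate of $\alpha_N$ on the flow-out of $N\setminus N_1$;
\item $r$ is the radial coordinate of $\alpha'$ where the latter is at least $L$;
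\item $2<r<L$ at all remaining points, which include those of $W$.
\end{itemize}
Extend $h$ to be $Z$-invariant on the flow-out of $N\setminus N_1$, and equal to $1$ elsewhere.

Let $\kappa_0=\{1\}\times[0,\epsilon]$. Choose a curve $\kappa_1\subset[1,\infty)\times[0,\epsilon]$ transverse to the rays through the origin. It should agree with $\kappa_0$ near $(1,\epsilon)$, contain $[2,L]\times\{\epsilon/2\}$, and end vertically at $(L+1,0)$. Let $\kappa_s$ interpolate linearly along the rays. We glue $C\times\C$ to $B^8$ along $N_2\times\{|w|^2\leq\epsilon\}$ and replace this part of $S^7$ by the hypersurface
\[
\big\{(y,w)\in C\times\C:\ (r(y),|w|^2)\in\kappa_{h(y)}\big\}.
\]
Where $h=1$ and $2\leq r\leq L$, it is given by $|w|^2=\epsilon/2$. Elsewhere $Z$ preserves $h$ and scales $(r,|w|^2)$. So it is transverse to $Z$. The domain we obtain is $B^8\bs(W\times D^2)$, which is homotopic to $W\times D^2$.

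The set $W\times\{|w|^2=\epsilon/2\}$ is a Zoll chart. Where $h<1$, the new contact form is toric. Where $h=1$, the characteristic flow is either a rotation of $w$, or the product of a rotation with a multiple of the Reeb flow of $\alpha_N$ or $\alpha'$, the speeds being constant along each orbit. Hence the form is tame.
\end{proof}

\section{Commuting subdomains with prescribed intersections}

\begin{proposition}\label{prop:model}
Let $W$ be a compact connected almost complex manifold of dimension $2n\geq6$. Let $\nu_1,\dots,\nu_m:S^n\times D^n\to W$ be embeddings, which may intersect one another. Assume that each of them, with the induced almost complex structure, has a standard formal embedding into $B^{2n}$. Then there exist
\begin{enumerate}[(i)]
\item a flexible domain $F^{2n}$, with flexible subdomains $G_1,\dots,G_m$ which commute tamely;
\item diffeomorphisms $G_j\cong Y_j\bs(S^n\times D^n)$, where $Y_j\subset G_j$ is a subcritical subdomain;
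\item a formal embedding $F\to W$ whose restriction to the $j$th copy of $S^n\times D^n$ is isotopic to $\nu_j$.
\end{enumerate}
\end{proposition}

The proof occupies this section. Fix a map from a finite wedge of circles $\Gamma$ to $W$ which is onto on $\pi_1$, and let $\Pi=\pi_1\Gamma$. Connect the cores of the $\nu_j$ to the base point. For $j<k$, lift their equivariant intersection number to an element $l_{jk}\in\Z[\Pi]$.

\subsection{Linked Zoll charts in the three-sphere}
Choose $m$ Hopf fibers in $S^3$, with disjoint congruent tubes around them. In each tube, the standard form is $dt+\sigma\,d\varphi$, where $t,\varphi\in\R/\Z$ and $\sigma\geq0$ is small. Fix a large integer $K$. Multiply the form by a positive function of $\sigma$ which equals $1/\sigma$ near $\sigma=1/K$, and equals $1$ near the core and the boundary of the tube. The new form is toric in the tubes and periodic outside them, hence tame. Near $\sigma=1/K$ it reads
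\[
d(\varphi+Kt)+(1/\sigma-K)\,dt.
\]
So each tube contains a Zoll chart whose base is an annulus around the Legendrian knot $\gamma_j=\{\sigma=1/K,\ \varphi+Kt=0\}$. Outside the tubes there is a further Zoll chart with base $D^2$. We give $\p B^4$ this contact form.

The $\gamma_j$ are unknots with pairwise linking number $1$. Their Thurston--Bennequin invariant is $1-K<-1$, so they are stabilized \cite{EF}.

Let $E$ be the sum of two copies of $B^4$ along the annulus around $\gamma_j$, using the same embedding on both sides. Smoothly, $E$ is a ball with a $2$-handle attached along an unknot, so it is a disc bundle over $S^2$. The complex trivializations of the two balls agree over the annulus. Hence $c_1(E)=0$, the Euler number is even, and $E\times D^*S^1\cong S^2\times S^1\times D^3$ embeds in $\R^6$. Since $SO(6)/U(3)=\C P^3$, almost complex structures on this manifold are determined by $c_1$. We obtain a formal embedding
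\begin{equation}\label{eq:E}
E\times D^*S^1\to\C^3.
\end{equation}
On the first copy of $B^4\times D^*S^1$, the induced trivialization of the tangent bundle is homotopic to the product of the standard one with a trivialization $\tau$ of the annulus.

\subsection{The domain $F$}
We first construct a product $H$ of $n-2$ Liouville surfaces. Each factor is a plumbing of $m$ copies of $D^*S^1$. In the first factor, write $l_{jk}$ as a sum of terms $\pm g$ with $g\in\Pi$, and plumb the $j$th and $k$th annuli once for each term, labeling the plumbing point by $g$. We add canceling terms to make the surface connected. In the other factors, plumb each pair of annuli exactly once. Let $Q_j\subset H$ be the product of the $j$th zero sections. It is an exact Lagrangian torus.

Map the first factor to $\Gamma$ by the homomorphism which records the label $g$ whenever a loop passes from the $j$th to the $k$th circle at the corresponding point, and records $g^{-1}$ in the opposite direction. This gives a map $H\to\Gamma$ which is null-homotopic on each $Q_j$. We are free to choose the signs of the plumbings in the first factor, and we do so in such a way that
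\begin{equation}\label{eq:Q}
Q_j\cdot Q_k=l_{jk}\in\Z[\Pi]\qquad(j<k).
\end{equation}
In each factor the zero sections are part of a basis of $H_1$. So we can trivialize the tangent bundle of the first factor in agreement with $\tau$ on every annulus. We trivialize the others in agreement, on every annulus, with an embedding of the annulus in $\C$.

By Proposition \ref{prop:product}, $B^4\times H$ is tame. Its boundary has disjoint Zoll charts with bases $D^2\times H$ and
\[
A_j=\{|p|\leq\epsilon\}\subset T^*(\gamma_j\times Q_j),\qquad j=1,\dots,m,
\]
where $|p|$ is a flat norm. Let $U^{2n-2}$ be the product of a ribbon surface of $\Gamma$ with a ball, and trivialize $TU$. The domain $D^2\times H$ has handles of index at most $n-2$. By immersion theory and general position, the map $H\to\Gamma$ is therefore realized by a formal embedding $D^2\times H\to U$ which respects the trivializations. Make it exact by Fact \ref{f:EM}.

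Let $Y$ be the sum of $B^4\times H$ and $U\times D^2$ along $D^2\times H$. It is subcritical, and it is homotopy equivalent to the mapping cylinder of $H\to\Gamma$, hence to $\Gamma$. The trivialization of $T(B^4\times H)$ extends over $Y$. By Proposition \ref{prop:sum}, $Y$ is tame and the charts $A_j\times S^1$ survive.

Now take separate copies $Y'_j=B^4\times D^*Q_j$. Each is tame and has a Zoll chart with base $A_j$. Define $F$ to be the sum of $Y$ and $\bigsqcup Y_j'$ along $\bigsqcup A_j$. Up to an isotopy specified below, $G_j\subset F$ is the sum of $Y$ and $Y'_j$ alone. The Legendrian $\gamma_j\times Q_j$ is loose in the open subset $S^3\times T^*Q_j$ of $\p Y_j'$. So $F$ and the $G_j$ are flexible by Fact \ref{f:loose}.

\subsection{The cutoffs}
Construct $F$ as in Proposition \ref{prop:sum}, using a separate surface $\Sigma_j$ for each $j$ and a cutoff on $A_j$ equal to $2$ for $|p|\leq\epsilon/2$. Then $F$ contains the disjoint regions
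\[
R_j=\{|p|\leq\epsilon/2\}\times\{1/2\leq r\leq3\}\subset A_j\times\Sigma_j.
\]
The part of $R_j$ with $r\leq1$ lies in the collars of $Y$ and $Y_j'$, and there $r=\rho$.

Let $b(|p|)$ decrease from $2$ near $|p|=0$ to $0$ near $|p|=\epsilon/2$, with $b'<0$ where $0<b<2$. On the union of $R_j$ with the collars $\{1/2\leq\rho\leq1\}$ of $Y$ and $Y'_j$, define a smooth function by
\[
f_j=r-b\ \text{ on }R_j,\qquad f_j=\rho\ \text{ elsewhere}.
\]
For $c\in(1/2,1)$, the level set $\{f_j=c\}$ is a closed hypersurface. It is transverse to $Z$: the only points to check lie over the saddle, and there $b=2-c\in(0,2)$. It bounds a copy of the sum of $Y$ and $Y_j'$.

Choose disjoint intervals $[c_j,c_j']\subset(1/2,1)$, and let $G_j$ be the domain bounded by $\{f_j=c_j'\}$. Let $\chi_j$ be a cutoff for $G_j$ which is a function of $f_j$ on $\{c_j\leq f_j\leq c_j'\}$ and is locally constant elsewhere.

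Outside $\bigcup R_j$, every $\chi_i$ is locally a function of $\rho$. On $R_j$, the cutoff $\chi_j$ is a function of $r-b(|p|)$, and the others are locally functions of $r$. The functions $r$ and $|p|^2$ live on different factors, so the $\chi_i$ commute. Along an orbit outside $\bigcup R_j$, a linear combination of the $\chi_i$ generates a constant multiple of a tame Reeb flow. Along an orbit in $R_j$, it generates the product of a linear flow on $\gamma_j\times Q_j$ with a constant multiple of the Hamiltonian flow of $r$ on the surface $\Sigma_j$. Both are tame. This proves (i).

\subsection{The topology of the subdomains}
From here on we work up to isotopy, and regard $G_j$ as a union of handles of $F$. Give the torus $\gamma_j\times Q_j$ a single top cell. Then $G_j$ has exactly one handle of index $n$. Let $Y_j\subset G_j$ and $F_0\subset F$ be the unions of the handles of smaller index.

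Up to homotopy, $G_j$ is obtained from $Y\simeq\Gamma$ by attaching $D^2\times Q_j$ along a null-homotopic map of $S^1\times Q_j$. The quotient $(D^2\times Q_j)/(S^1\times Q_j)$ is the double suspension of a torus with a disjoint base point. It is therefore a wedge of spheres of dimension at least $2$, exactly one of which has dimension $n$. Call this sphere $a_j$. Then $\pi_1G_j=\pi_1F=\Pi$ and
\begin{equation}\label{eq:wedge}
G_j\simeq Y_j\vee a_j,\qquad F\simeq F_0\vee a_1\vee\dots\vee a_m.
\end{equation}

The domain $G_j$ contains $E\times D^*Q_j$, and hence the submanifold $M_j=S^2\times Q_j$. It has trivial normal bundle, lifts to the universal cover, and passes once over the $n$-handle. So we may take $a_j$ to be homologous to $M_j$ in the universal cover. For $j<k$, the manifolds $M_j$ and $M_k$ meet only in $B^4\times H$. There they are the products of $Q_j$ and $Q_k$ with discs bounded by $\gamma_j$ and $\gamma_k$. These knots link once, so \eqref{eq:Q} gives
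\begin{equation}\label{eq:a}
a_j\cdot a_k=l_{jk}\quad(j<k),\qquad a_j\cdot a_j=0.
\end{equation}
As $\Pi$ has no elements of order two, the last equation shows that the self-intersection invariant of an immersion representing $a_j$ is supported at $1\in\Pi$. Local kinks remove it. By \cite[Thm.~5.2]{Wall}, we may assume that $a_j$ is embedded in $G_j$.

Next we determine the formal data of $a_j$. Multiplying \eqref{eq:E} by annuli in $\C$ gives a formal embedding $E\times D^*Q_j\to\C^n$. By our choices, the trivialization it induces agrees on $B^4\times D^*Q_j$ with that of $TY$, up to homotopy. These trivializations therefore combine to a complex trivialization of $TF$. Moreover, $G_j$ is obtained from $E\times D^*Q_j$ by attaching handles of index at most $n-1$, namely those which build $Y$ from $B^4\times D^*Q_j$. Immersion theory extends our formal embedding to an immersion of $G_j$ inducing the trivialization. Since $n+(n-1)<2n$, general position turns it into a formal embedding $G_j\to\C^n$.

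Every embedded $n$-sphere in $\R^{2n}$ is regularly homotopic to the standard one, by the Whitney--Smale classification of immersions. Transport the standard normal framing to $a_j$ along such a regular homotopy. The resulting neighborhood $S^n\times D^n\subset G_j$ then has a standard formal embedding into $B^{2n}$.

Finally, push this neighborhood off $Y_j$ by general position and join it to $Y_j$ by an arc. By \eqref{eq:wedge}, the inclusion $Y_j\bs(S^n\times D^n)\subset G_j$ is a homotopy equivalence. Both sides have handles of index at most $n\leq2n-3$, so the complement is an $h$-cobordism. It is a product, because free groups have trivial Whitehead group. This proves (ii).

\subsection{The embedding into $W$}
Take $m$ small standard framed discs $(\Delta_j,\p\Delta_j)\subset(F_0,\p F_0)$ of dimension $n$. Move each of them by its own isotopy of $F_0$, so that the boundaries end up disjoint and $\Delta_j\cdot\Delta_k=l_{jk}$ for $j<k$. This is done by pushing the boundaries through one another along suitable loops, as in \cite[Thm.~5.8]{Wall}. Attach $n$-handles along the framed spheres $\p\Delta_j$ to obtain a manifold $F'$. It contains $m$ framed spheres, each the union of a disc $\Delta_j$ and a core.

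\begin{lemma}\label{lem:extend}
Let $e$ be an orientation-preserving embedding of $F_0$ in the interior of a connected oriented $2n$-manifold $M$. Let $b_1,\dots,b_m\subset M$ be positively framed embedded $n$-spheres with base paths, such that $b_j\cdot b_k=e_*l_{jk}$ for $j<k$. Then $e$ extends to an embedding of $F'$ which takes the $j$th framed sphere to one isotopic to $b_j$.
\end{lemma}

\begin{proof}
Move $b_j$ off $e(F_0)$ by general position. Push a finger along its base path so that it meets $e(F_0)$ in a small standard disc. Then apply an ambient extension of the $j$th isotopy above, so that $b_j\cap e(F_0)=e(\Delta_j)$ as framed discs. The complementary discs are embedded, and their pairwise equivariant intersection numbers vanish. Removing $e(F_0)$ does not change $\pi_1M$, and $n\geq3$. So the Whitney trick makes these discs disjoint, by isotopies relative to their boundaries. Their framed neighborhoods are the required handles.
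\end{proof}

By \eqref{eq:a}, the lemma applies to $F_0\subset F$ and the spheres $a_j$. The resulting embedding $F'\to F$ is a homotopy equivalence by \eqref{eq:wedge}. As before, the $s$-cobordism theorem shows that it is isotopic to a diffeomorphism.

Next, $TF_0$ and the pullback of $TW$ to $\Gamma$ are trivial complex bundles, and $F_0$ has handles of index at most $n-1$. So the composition $F_0\to\Gamma\to W$ is homotopic to a formal embedding. Apply the lemma to this embedding and to the $\nu_j$. We obtain an embedding $F\cong F'\to W$ which takes $a_j$ to a framed sphere isotopic to $\nu_j$.

The two almost complex structures on $F$ are homotopic over $F_0$. They are also homotopic over each $a_j$, since both are induced there by the standard embedding $S^n\times D^n\subset B^{2n}$. By \eqref{eq:wedge}, and since $SO(2n)/U(n)$ is simply connected, they are homotopic over $F$. This proves (iii) and completes the proof of Proposition \ref{prop:model}. \qed

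\section{Flexible handle attachments}

\subsection{A smooth normal form}

\begin{lemma}\label{lem:normal}
Let $X$ be a connected Weinstein domain of dimension $2n+2\geq8$. Then $X$ is diffeomorphic to $W\times D^2$ with $(n+1)$-handles attached along $\nu_j\times I_j$, where:
\begin{itemize}
\item $W^{2n}$ is a connected handlebody with handles of index at most $n$, and $\p W$ also bounds a handlebody with handles of index less than $n$;
\item each $\nu_j:S^n\times D^n\to W$ is an embedding, and the $I_j\subset\p D^2$ are disjoint arcs.
\end{itemize}
\end{lemma}

\begin{proof}
By Cieliebak's splitting theorem \cite[Sec.~14.4]{CE}, the subcritical part of $X$ is $W\times D^2$, where $W$ has handles of index at most $n$. Along the belt sphere of each $n$-handle of $W$, attach a second $n$-handle which undoes the surgery. This achieves the condition on $\p W$. The belt spheres bound the cocores in $\p(W\times D^2)$, so the product only acquires summands $S^n\times D^{n+2}$. We cancel these by new $(n+1)$-handles. Thus $X$ is still obtained from $W\times D^2$ by attaching handles along a framed link of $n$-spheres.

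By general position the link misses the spine of one page, so it can be moved into $W\times I$ for an arc $I$. We call the coordinate on $I$ the height. By the compression theorem \cite{RS}, we may assume that the first framing vector points vertically upward. The link then projects to a framed immersion in $W$ with transverse double points. Heights can be changed freely by isotopy, provided that the upper and lower sheets at each double point are preserved.

We remove a double point as follows. Replace $W$ by $W\#(S^n\times S^n)$, which does not change $\p W$. This adds two $n$-handles to $W\times D^2$. Cancel them by $(n+1)$-handles along $e_+=S^n\times\{*\}$ and $e_-=\{*\}\times S^n$, with product framings, placing $e_+$ near the top of $I$ and $e_-$ near the bottom. Slide the upper sheet over $e_+$ and the lower sheet over $e_-$, along parallel arcs. The two sheets acquire a second double point, coming from $e_+\cap e_-$, and the same sheet is on top at both points. Choose the signs of the slides so that the two points have opposite signs. The Whitney circle is null-homotopic, so a Whitney move in $W$ cancels them. It lifts to an isotopy of the link, because one Whitney arc can be placed entirely above the other.

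Do this for each of the original double points. The original components now project to disjoint embedded spheres. Each $e_+$ is embedded and lies above everything it crosses, and each $e_-$ is embedded and lies below everything it crosses. We may therefore put all components at constant, pairwise distinct heights.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The statement about entropy follows from tameness by Lemma \ref{lem:tame}(i). Subcritical domains of dimension at most $6$ are covered by Lemma \ref{lem:sub}, and the others are flexible. So let $X$ be connected and flexible, of dimension $2n+2$. We argue by induction on $n\geq3$.

Present $X$ as in Lemma \ref{lem:normal}, and choose $\theta_j\in I_j$. By the connectivity of \eqref{eq:stable}, we may assume that the almost complex structure on $W\times D^2$ has the form $J\oplus i$. Give $W$ a flexible Weinstein structure in the class of $J$. Then $W\times\p D^2$ is a Zoll chart for a tame form on $\p(W\times D^2)$. For $n=3$ this is Proposition \ref{prop:binding}. For $n\geq4$ it follows from the inductive hypothesis and Proposition \ref{prop:product}.

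Lemma \ref{lem:handle} describes the $j$th handle of $X$ by a standard formal embedding $\iota_j:\nu_j\to B^{2n}$. We can therefore apply Proposition \ref{prop:model}, and obtain subdomains $G_j\subset F$ and a formal embedding $F\to W$. We also have formal embeddings
\[
\mathrm{id}\bs\iota_j:\ G_j\cong Y_j\bs(S^n\times D^n)\longrightarrow Y_j\bs B^{2n}\cong Y_j.
\]
Since $F$ and the $G_j$ are flexible, Fact \ref{f:EM} makes all of these embeddings exact.

The subcritical domains $Y_j$ have dimension $2n$. They are tame by Lemma \ref{lem:sub} if $n=3$, and by induction otherwise. Hence the boundary of
\[
(W\times D^2)\sqcup(Y_1\times D^2)\sqcup\dots\sqcup(Y_m\times D^2)
\]
has a tame form with disjoint Zoll charts whose bases are $F,G_1,\dots,G_m$. Let $X'$ be the sum along the $G_j$, placed at the angles $\theta_j$. It is tame by Proposition \ref{prop:sum}, and flexible by Fact \ref{f:loose}.

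It remains to identify $X'$ as an almost complex manifold. The piece attached at $\theta_j$ is a boundary connected sum of two pieces. The first is $Y_j\times D^2$ glued along a thickened page $Y_j$, which only adds a collar. The second is $B^{2n}\times D^2$ glued along $S^n\times D^n$ by means of $\iota_j$. By Proposition \ref{prop:model}(iii), its attaching region is isotopic to $\nu_j\times I_j$ within $W\times I_j$. These isotopies have disjoint supports, as the arcs $I_j$ are disjoint. So the second piece is the $j$th handle of $X$, with its almost complex structure.

Thus $X'$ is diffeomorphic to $X$, with a homotopic almost complex structure. By Fact \ref{f:CE} the two domains are homotopic, and their boundaries are contactomorphic. \qed

\section{Applications}\label{sec:app}

\subsection{Almost contact classes}

\begin{corollary}\label{cor:class}
Let $(M,\xi)$ be a Weinstein fillable contact manifold of dimension at least $7$. Then $\xi$ is homotopic, as an almost contact structure, to a Weinstein fillable contact structure which has a Reeb flow of zero entropy.
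\end{corollary}

\begin{proof}
Give a filling the flexible structure of Fact \ref{f:CE} and apply Theorem \ref{thm:main}.
\end{proof}

\begin{example}
Let $Q$ be a closed hyperbolic manifold of dimension at least $4$. The canonical contact structure on $S^*Q$ forces entropy \cite{MS}, yet the same almost contact class contains a Weinstein fillable structure with a tame Reeb flow.
\end{example}

\begin{example}
On a closed simply connected $7$-manifold with torsion-free $\pi_2$, almost contact structures exist and every class of them is Weinstein fillable \cite[Thm.~1.3]{BCS}. Hence every such class contains a contact structure with a Reeb flow of zero entropy.
\end{example}

\subsection{Fundamental groups and affine varieties}

\begin{corollary}
For each $n\geq2$, every finitely presented group is the fundamental group of a Weinstein fillable contact $(2n+1)$-manifold with a Reeb flow of zero entropy. In each even dimension at least $6$, there is a tame Weinstein domain which is not homotopy equivalent to any smooth affine variety.
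\end{corollary}

\begin{proof}
Thicken a presentation complex to a parallelizable handlebody $X^{2n+2}$. It has a subcritical Weinstein structure and $\pi_1(\p X)=\pi_1(X)$, so Theorem \ref{thm:main} applies. For the second claim, take a finitely presented group which is not the fundamental group of a smooth variety \cite{Mor}.
\end{proof}

\subsection{Products with a flexible factor}
By \cite{Cote}, exponential multiplicative growth survives taking the product with a Weinstein manifold whose wrapped Fukaya category is nonzero. A flexible factor removes the forced entropy as well as the growth.

\begin{corollary}
Let $X$ be any Weinstein domain of positive dimension. If $Y$ is subcritical, or flexible of dimension at least $6$, then $X\times Y$ is tame. In particular, $X\times D^2$ is always tame.
\end{corollary}

\begin{proof}
In the first case the product is subcritical. In the second it has dimension at least $8$, and it is flexible by \cite[Sec.~3]{MuS}.
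\end{proof}

\begin{remark}
Two cases remain open. The first is that of flexible $6$-dimensional domains with critical handles. There the page $W$ is $4$-dimensional, and neither Fact \ref{f:EM} nor the Whitney trick is available. The second is that of manifolds with no Weinstein filling. For instance, we do not know whether a closed hyperbolic $5$-manifold can carry a Reeb flow of zero entropy.
\end{remark}

\end{document}
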